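\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,url,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator\Rips{Rips}
\DeclareMathOperator\Lk{Lk}

\begin{document}

\title[Compactness properties of metabelian groups]{Compactness properties of metabelian groups and the $\mathrm{FP}_m$-conjecture}
\author{Claude}
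\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compactly generated metabelian locally compact group is of type $\mathrm{C}_m$ if and only if its Bieri-Strebel invariant is $m$-tame. The same condition characterizes type $\mathrm{CP}_m$ over any nonzero commutative ring. For $m=2$ this is Cornulier's criterion for compact presentability. For discrete groups, it is the $\mathrm{FP}_m$-conjecture of Bieri and Groves.

We also determine all higher geometric invariants of these groups, which in the discrete case proves the $\Sigma^m$-conjecture. The main tool is a direct sum decomposition for locally compact $\Z^n$-modules filtered by Euclidean balls.
\end{abstract}
\maketitle

\section{Introduction}

We fix a compactly generated locally compact (LC) group $G$, together with a closed abelian normal subgroup $M$ such that $Q=G/M$ is abelian. The extension need not split. Left conjugation makes $M$ a $Q$-module. Write $Q^*\subseteq G^*$ for the spaces of continuous homomorphisms to $\R$. For $\chi\in Q^*$, let $Q_\chi$ and $G_\chi$ be the submonoids on which $\chi\ge 0$. Following \cite{Co}, we view the invariant of Bieri and Strebel as the cone
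\[\Gamma=\Gamma_Q(M)=\{0\}\cup\{\chi\in Q^*:\ M\text{ is not compactly generated over }Q_\chi\}.\]
For $M=\overline{[G,G]}$ it is denoted by $\Gamma(G)$. (It is shown in \cite{Co} that all choices of $M$ give the same subset of $G^*$; we will not need this.)

Cornulier \cite{Co} proved that $G$ is compactly presentable exactly when $\Gamma$ contains no line, the discrete case being due to Bieri and Strebel \cite{BS}. Compact presentability is the second term in the sequence of compactness properties $\mathrm{C}_m$ of Abels and Tiemeyer \cite{AT}. These have homological counterparts $\mathrm{CP}_m$, and for discrete groups the two sequences are the usual properties $\mathrm{F}_m$ and $\mathrm{FP}_m$. Definitions are recalled in \S\ref{s-sigma}. Our purpose is to read all of them from $\Gamma$.

\begin{defn}
Let $\Gamma^{[m]}$ be the set of sums $\chi_1+\dots+\chi_k$ with $1\le k\le m$ and $\chi_i\in\Gamma\smallsetminus\{0\}$. The cone $\Gamma$ is {\bf $m$-tame} if $0\notin\Gamma^{[m]}$.
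\end{defn}

Thus $2$-tame means containing no line. Throughout, $R$ is an arbitrary nonzero commutative ring.

\begin{thm}\label{main}
For every $m\ge 1$, the following are equivalent:
\begin{enumerate}
\item $G$ is of type $\mathrm{C}_m$;
\item $G$ is of type $\mathrm{CP}_m$ over $R$;
\item $\Gamma$ is $m$-tame.
\end{enumerate}
In particular, a finitely generated metabelian group is of type $\mathrm{FP}_m$ if and only if it is of type $\mathrm{F}_m$, if and only if its Bieri-Strebel invariant is $m$-tame.
\end{thm}

The last assertion settles the $\mathrm{FP}_m$-conjecture of Bieri and Groves \cite{BG}. Beyond $m=2$, it was proved by \AA berg \cite{Ab} for groups of finite Pr\"ufer rank, by Kochloukova \cite{K1} when $M$ is torsion of Krull dimension one (see also Bux \cite{Bu}), and by Bieri and Harlander \cite{BH} for $m=3$ and split extensions. The necessity of tameness was known for split extensions and for torsion $M$, by work of Noskov \cite{No} and Kochloukova \cite{K1}. To our knowledge, the general statement was open for each $m\ge 3$.

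Theorem \ref{main} is the case $\chi=0$ of a result on the invariants $\Sigma^m(G)$ and $\Sigma^m(G;R)$ of Bieri, Neumann, Strebel and Renz, which were extended to LC groups by Bux, Hartmann and Quintanilha \cite{BHQ1,BHQ2}.

\begin{thm}\label{sigma}
For every $m\ge 1$ and $\chi\in Q^*$, the following are equivalent:
\begin{enumerate}
\item\label{i-htp} $\chi\in\Sigma^m(G)$;
\item\label{i-hml} $\chi\in\Sigma^m(G;R)$;
\item\label{i-tame} neither $0$ nor $\chi$ belongs to $\Gamma^{[m]}$.
\end{enumerate}
In particular, if $G$ is of type $\mathrm{C}_m$, then
\[\Sigma^m(G)=\Sigma^m(G;R)=G^*\smallsetminus\Gamma(G)^{[m]}.\]
\end{thm}

See \S\ref{s-end}. For discrete groups this formula is known as the $\Sigma^m$-conjecture. Earlier cases include finite Pr\"ufer rank (Meinert \cite{Me}), torsion modules of Krull dimension one (Kochloukova \cite{K2}), as well as $m=2$, and $m=3$ for split extensions (Harlander and Kochloukova \cite{HK2,HK3}).

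\begin{cor}\label{coro}
Let $m\ge 1$.
\begin{enumerate}
\item\label{c1} If $G$ is of type $\mathrm{C}_m$, so is its quotient by any closed normal subgroup.
\item\label{c2} $G$ is of type $\mathrm{C}_m$ if and only if $M\rtimes Q$ is.
\item\label{c3} If $G$ is of type $\mathrm{C}_{n+1}$, where $n=\dim Q^*$, then it is of type $\mathrm{C}_m$.
\end{enumerate}
\end{cor}

Let us now describe the result on modules behind these theorems. One easily reduces to $Q=\Z^n\subseteq\R^n$. Let $M_0$ be a compactly generated open subgroup generating $M$ as a module. For $X\subseteq\R^n$, let $M_X$ be the sum of the translates of $M_0$ by the elements of $X\cap Q$. Given a closed Euclidean ball $B$ with interior $B^\circ$, the group $M_B/M_{B^\circ}$ is generated by the contributions of the lattice points on the sphere $\partial B$. We prove (Theorem \ref{clusters}) that these points can be grouped into clusters, of diameter bounded independently of $B$, whose contributions form a {\it direct} sum. For large $B$, only clusters in directions close to $-\Gamma$ contribute. If $\Gamma$ is $m$-tame, any $m$ of them lie in an open hemisphere, and hence fit, together with $B^\circ\cap Q$, in a smaller ball. This allows us to use the radius as a Morse function on a contractible poset of subsets of $G$.

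Filtering $M$ by Euclidean balls goes back to \cite{BS}, and Lemma \ref{inward} is a version of the geometric lemma used there. Lemma \ref{orders} adapts the classical proof that an ideal has finitely many initial ideals \cite{MR}; for the use of convergent orders in that context, see \cite{Si}. The topological framework is that of Brown \cite{Br} and Bestvina-Brady \cite{BB}, with coset complexes in the spirit of Abels-Holz \cite{AH} as links. The obstruction in \S\ref{s-nec} is a variant of \AA berg's use of products of trees \cite{Ab}. The proofs do not rely on any previously known case of the theorems, nor on the structure theory of \cite{Co}.

\section{Basic facts}

\subsection{Compactness properties and geometric invariants}\label{s-sigma}

We identify a poset with its order complex. We freely use the {\bf carrier principle}: if each element $w$ of a poset $W$ is assigned a contractible subcomplex $K(w)$ of a complex $K$, increasing with $w$, then there is a map $W\to K$ sending every simplex with top element $w$ into $K(w)$, and any two such maps are homotopic.

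Call an inclusion of complexes $X\subseteq X'$ {\bf $m$-trivial} if every map $\mathbf{S}^l\to X$ with $-1\le l<m$ extends to a map from the $(l+1)$-disc to $X'$. For $l=-1$ this says that $X'$ is nonempty. An ascending sequence $(X_i)_{i\ge 1}$ is {\bf essentially $(m-1)$-connected} if for every $i$ some inclusion $X_i\subseteq X_j$ is $m$-trivial. It is {\bf essentially $(m-1)$-acyclic} if for every $i$ some inclusion $X_i\subseteq X_j$ is zero on $\tilde H_l(-;R)$ for all $l<m$. The first property implies the second, since by induction on skeleta it makes the $(m-1)$-skeleton of $X_i$ null-homotopic in some $X_j$.

For a metric space $X$, let $\Rips_i(X)$ be the poset of nonempty finite subsets of diameter $\le i$. We say that $X$ is {\bf coarsely $(m-1)$-connected} (resp.\ {\bf acyclic}) if $(\Rips_i(X))$ is essentially so. These properties are invariant under coarse equivalence.

Endow $G$ with the left-invariant word metric of a compact generating subset, and subsets of $G$ with the restricted metric. Then $\Sigma^m(G)$ (resp.\ $\Sigma^m(G;R)$) is the set of $\chi\in G^*$ for which $G_\chi$ is coarsely $(m-1)$-connected (resp.\ acyclic). The group $G$ is of {\bf type $\mathrm{C}_m$} if $0\in\Sigma^m(G)$, and of {\bf type $\mathrm{CP}_m$} over $R$ if $0\in\Sigma^m(G;R)$. This is the metric form of the definitions, given in \cite{BHQ2}. For discrete groups, they agree with the classical notions \cite{Br,AT,BHQ1,BHQ2}.

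A compactly generated LC abelian group has a cocompact lattice isomorphic to some $\Z^d$, so it is coarsely $(m-1)$-connected for all $m$. If it is a closed subgroup of $G$, this also holds for the restricted metric, which is coarsely equivalent to its own word metric. We refer to \cite[Chapter 4]{CH} for these facts on coarse geometry.

\subsection{Comparing two posets}

The following is a filtered form of Quillen's fibre lemma \cite{Qu}.

\begin{lem}\label{fibre}
Let $X=\bigcup X_i$ and $Y=\bigcup Y_i$ be ascending unions of subposets. Let $\lhd$ be a relation between $X$ and $Y$ such that $x'\le x\lhd y\le y'$ implies $x'\lhd y'$. Write $X_i(y)=\{x\in X_i:x\lhd y\}$ and $Y_i(x)=\{y\in Y_i:x\lhd y\}$. Suppose that for every $i$ there is $j\ge i$ such that all inclusions
\[X_i(y)\subseteq X_j(y)\quad(y\in Y_i),\qquad Y_i(x)\subseteq Y_j(x)\quad(x\in X_i)\]
are $m$-trivial. Then $(X_i)$ is essentially $(m-1)$-connected (resp.\ acyclic) if and only if $(Y_i)$ is.
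\end{lem}
\begin{proof}
Order $W_i=X_i\sqcup Y_i$ by keeping the given orders and declaring $x<y$ when $x\lhd y$. The situation is symmetric under reversing the orders, so it suffices to compare $(X_i)$ with $(W_i)$.

Given $i$, we construct a map $s$ from the $m$-skeleton of $W_i$ to some $X_j$, which is the identity on simplices of $X_i$, and sends each simplex with top element $y\in Y_i$ into $X_j(y)$. Suppose this is done in dimensions $<k$, where $0\le k\le m$. The boundary of a $k$-simplex with top element $y\in Y_i$ is sent into $X_j(y)$. By assumption, it can be filled in $X_{j'}(y)$, with $j'$ depending only on $j$. This completes the induction.

Both $s$ and the inclusion send a simplex with top element $w$ into the cone $(W_j)_{\le w}$, so they are homotopic in $W_j$. Hence spheres and cycles of dimension $<m$ in $W_i$ can be moved into $X_j$, which gives one implication. Conversely, if a sphere or cycle of dimension $<m$ in $X_i$ bounds in $W_{i'}$, we can take it and its filling to be cellular, and apply the map $s$ attached to $i'$.
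\end{proof}

\subsection{Posets cut out by convex sets}

If $\cT$ is a family of sets, ordered by inclusion, write $\cT(F)=\{T\in\cT:F\subseteq T\}$.

\begin{lem}\label{convex}
Let $X\subseteq\R^n$ be convex, and let $(U_z)_{z\in S}$ be convex, relatively open subsets of $X$. For $x\in X$ set $T(x)=\{z:x\in U_z\}$. Let $\cT$ be a family of finite subsets of $S$ such that every $T(x)$ belongs to $\cT$, and every member of $\cT$ is contained in some $T(x)$. If $F$ is contained in some $T(x)$, then $\cT(F)$ is contractible.
\end{lem}
\begin{proof}
We use two theorems of McCord \cite[Theorems 2 and 6]{Mc}. First, a poset, with the topology whose open sets are the upward closed subsets, is weakly equivalent to its order complex. Second, a continuous map is a weak equivalence if it is one over each member of a basis of the target.

Write $U_T=\{x\in X:T\subseteq T(x)\}$, and consider the map $U_F\to\cT(F)$, $x\mapsto T(x)$. The subsets $\cT(T)$, for $T\in\cT(F)$, form a basis of contractible open sets. The preimage of $\cT(T)$ is $U_T$, which is open, convex and nonempty. So the map is a weak equivalence, and its source is convex and nonempty.
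\end{proof}

\subsection{Posets of cosets}

Let $V$ be an abelian group with a finite family of subgroups $(V_z)_{z\in S}$, and write $V_T=\sum_{z\in T}V_z$ for $T\subseteq S$. Given a family $\cT$ of subsets of $S$, let $\cL$ be the set of pairs $(T,c)$, where $T\in\cT$ and $c\subseteq V$ is a coset of $V_T$. It is ordered by inclusion in both coordinates.

\begin{lem}\label{cosets}
Let $m\ge 0$, and let $S=\bigsqcup_j S_j$ be a partition such that $V=\bigoplus_jV_{S_j}$. Suppose that $\cT(F)$ is contractible whenever $F$ is contained in a (possibly empty) union of at most $m$ parts $S_j$ with $V_{S_j}\neq\{0\}$. Then $\cL$ is $(m-1)$-connected.
\end{lem}
\begin{proof}
Call box a subset $\sigma=\prod_j\sigma_j$ of $V$, with $\sigma_j\subseteq V_{S_j}$ finite and nonempty. Its dimension is $\sum_j(|\sigma_j|-1)$. Let $\cB$ be the poset of boxes of dimension $\le m$. It is a directed union of face posets of $m$-skeleta of products of simplices, so it is $(m-1)$-connected. We apply Lemma \ref{fibre} to $\cB$ and $\cL$, with constant filtrations, and with $\sigma\lhd(T,c)$ meaning $\sigma\subseteq c$.

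Since $V_T=\bigoplus_jV_{T\cap S_j}$, each coset $c$ of $V_T$ is a product of nonempty subsets of the $V_{S_j}$. So the elements of $\cB$ contained in $c$ form an $(m-1)$-connected poset, for the same reason as $\cB$.

Now fix $\sigma\in\cB$. The poset of pairs $(T,c)$ with $\sigma\subseteq c$ is isomorphic to $\cT_\sigma=\{T\in\cT:\sigma-\sigma\subseteq V_T\}$. Let $S_\sigma$ be the union of those $S_j$ for which $|\sigma_j|>1$. There are at most $m$ of them, and they satisfy $V_{S_j}\ne\{0\}$. We have $\sigma-\sigma\subseteq V_{S_\sigma}$ and $V_T\cap V_{S_\sigma}=V_{T\cap S_\sigma}$. Hence $\cT_\sigma$ is the union of the $\cT(F)$, where $F$ ranges over the nonempty finite collection of subsets of $S_\sigma$ such that $\sigma-\sigma\subseteq V_F$. These subposets are upward closed, so they cover the order complex. Since $\cT(F)\cap\cT(F')=\cT(F\cup F')$, all their intersections are contractible. By the nerve theorem, $\cT_\sigma$ is contractible.
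\end{proof}

\section{Modules filtered by balls}\label{s-mod}

In this section $Q=\Z^n$, with $n\ge 1$, is the standard lattice in the Euclidean space $\R^n$, and $M$ is an LC $Q$-module. Both are written additively, and $q\in Q$ acts by $a\mapsto t^qa$. We fix a compactly generated open subgroup $M_0$ generating $M$ as a module, and write
\[M_q=t^qM_0\quad(q\in Q),\qquad M_X=\sum_{q\in X\cap Q}M_q\quad(X\subseteq\R^n).\]
If $\Phi\subseteq Q$ is finite, then $M_\Phi$ is compactly generated. Its discrete quotients are finitely generated abelian groups, so its open subgroups satisfy the ascending chain condition. As $M_F$ is open for every nonempty $F\subseteq Q$, we deduce, for every $X$:
\begin{equation}\label{acc}
M_\Phi\cap M_X\subseteq M_F\quad\text{for some finite }F\subseteq X\cap Q.
\end{equation}

\subsection{Directions outside the cone}

For a unit vector $u$ and $h\in\R$, set $H(u,h)=\{q\in Q:\langle u,q\rangle<h\}$. Let $\Delta$ be the set of unit vectors $u$ such that $-\langle u,\cdot\rangle\in\Gamma_Q(M)$.

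\begin{lem}\label{delta}
A unit vector $u$ lies outside $\Delta$ if and only if $M_0\subseteq M_{H(u,0)}$. The set $\Delta$ is compact.
\end{lem}
\begin{proof}
Put $\psi=-\langle u,\cdot\rangle$. The $M_{H(u,h)}$ form a chain of open $Q_\psi$-submodules with union $M$. If $M$ is compactly generated over $Q_\psi$, then one of them equals $M$, and by translation all of them do.

Conversely, suppose that $M_0\subseteq M_{H(u,0)}$. By (\ref{acc}), there are $\eps>0$ and a finite subset $F\subseteq H(u,-\eps)$ with $M_0\subseteq M_F$. Then $M_{H(u,h)}=M_{H(u,h-\eps)}$ for all $h$. So $M=M_{H(u,0)}$, and $M_0$ generates $M$ over $Q_\psi$. The same $F$ and $\eps$ work for all unit vectors near $u$, so $\Delta$ is closed.
\end{proof}

\begin{lem}\label{inward}
Let $\eta>0$. The following holds for every closed ball $B$, with center $x$ and large enough radius $r$: if $z\in\partial B\cap Q$ and $M_z\not\subseteq M_{B^\circ}$, then $|(z-x)/r-u|<\eta$ for some $u\in\Delta$.
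\end{lem}
\begin{proof}
The unit vectors at distance $\ge\eta$ from every point of $\Delta$ form a compact set. By the previous proof, there are $\eps,c>0$ such that for each $v$ in this set, $M_0\subseteq M_F$ for some $F\subseteq H(v,-\eps)$ consisting of vectors of norm $\le c$. If $z=x+rv$, then for $q\in F$ we have $|z+q-x|^2\le r^2-2r\eps+c^2$. For $r>c^2/2\eps$ this gives $M_z\subseteq M_{z+F}\subseteq M_{B^\circ}$.
\end{proof}

\subsection{Leading coefficients}

Consider a decomposition $Q=L\oplus Q'$ with $Q'\neq\{0\}$, and set $N=M_L$. This is an open $\Z[L]$-submodule of $M$. By an order on $Q'$ we mean a translation-invariant total order. For such an order, define
\[K(\prec)=N\cap\sum_{q\in Q',\;q\prec 0}t^qN.\]
A sequence of orders $\prec_i$ {\bf converges} to $\prec$ if, on each given pair of elements, $\prec_i$ agrees with $\prec$ for large $i$.

\begin{lem}\label{orders}
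If $\prec_i$ converges to $\prec$, then $K(\prec_i)=K(\prec)$ for large $i$.
\end{lem}
\begin{proof}
Choose a basis $b_1,\dots,b_d$ of $Q'$ consisting of $\prec$-positive elements, and let $\Lambda$ be the monoid it generates. We can assume that the $b_k$ are positive for every $\prec_i$ as well. By Dickson's lemma, all these orders are then well-orders on $\Lambda$. If $<$ is any of them and $\alpha\in\Lambda$, consider the $\Z[L]$-module
\[K_\alpha(<)=\Big\{a\in N:\ t^\alpha a\in\sum_{\beta\in\Lambda,\;\beta<\alpha}t^\beta N\Big\}.\]
We have $K_0(<)=\{0\}$, and $K_\alpha(<)\subseteq K_{\alpha+\gamma}(<)$ for $\gamma\in\Lambda$. Every finite subset of $Q'$ can be translated into $\Lambda$ by an element of $\Lambda$, so $K(<)=\bigcup_\alpha K_\alpha(<)$. Moreover, for $\alpha\neq 0$, the module $K_\alpha(<)$ contains
\[U=N\cap t^{-b_1}N\cap\dots\cap t^{-b_d}N,\]
because $\alpha-b_k\in\Lambda$ for some $k$. Since $U$ is open, the image of $M_0$ in $N/U$ is a finitely generated group. Hence $N/U$ is a finitely generated $\Z[L]$-module.

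It follows that $\bigoplus_{\alpha\neq 0}(K_\alpha(\prec)/U)X^\alpha$ is a submodule of the noetherian module $(N/U)[X_1,\dots,X_d]$ over $\Z[L][X_1,\dots,X_d]$. So it is generated by finitely many elements $(a+U)X^\alpha$. For each of them, the fact that $a\in K_\alpha(\prec)$ is witnessed by finitely many inequalities $\beta\prec\alpha$. Therefore, for all large $i$,
\begin{equation}\label{incl}
K_\alpha(\prec)\subseteq K_\alpha(\prec_i)\quad\text{for all }\alpha\in\Lambda.
\end{equation}
Fix such an $i$. We show that all these inclusions are equalities.

Call a finite sum $\sum_{\beta\in F}t^\beta a_\beta$, with $F\subseteq\Lambda$, reduced if $a_\beta\in N\smallsetminus K_\beta(\prec_i)$ for all $\beta\in F$. Every element $v$ of $\sum_{\beta\in\Lambda,\,\beta\prec_i\alpha}t^\beta N$ is a reduced sum with indices $\prec_i\alpha$. Indeed, if $v=0$ take the empty sum. Otherwise let $\beta\in\Lambda$ be $\prec_i$-minimal such that $v=t^\beta a_\beta+v'$ with $a_\beta\in N$ and $v'\in\sum_{\gamma\in\Lambda,\,\gamma\prec_i\beta}t^\gamma N$. Minimality forces $a_\beta\notin K_\beta(\prec_i)$, and we conclude by well-founded induction applied to $v'$.

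Now suppose that $a\in K_\alpha(\prec_i)\smallsetminus K_\alpha(\prec)$. Writing $-t^\alpha a$ as a reduced sum with indices $\prec_i\alpha$, we get a relation $\sum_{\beta\in F}t^\beta a_\beta=0$ with $\alpha\in F$ and $a_\alpha=a$. By (\ref{incl}) and the choice of $a$, we have $a_\beta\notin K_\beta(\prec)$ for every $\beta\in F$. This is absurd for the $\prec$-largest element of $F$.
\end{proof}

\subsection{Decomposition along a sphere}

Given a closed Euclidean ball $B$, write
\[S=\partial B\cap Q,\qquad V=M_B/M_{B^\circ},\]
and for $T\subseteq S$ let $V_T$ be the image of $M_T$ in $V$.

\begin{thm}\label{clusters}
There is a constant $D$ such that for every closed ball $B$, the set $S$ has a partition into subsets $S_j$ of diameter $\le D$, called {\bf clusters}, with $V=\bigoplus_jV_{S_j}$.
\end{thm}
\begin{proof}
Say that $S'\subseteq S$ is split if the kernel of the surjection $\bigoplus_{z\in S}M_z\to V$ is stable under projection to the coordinates in $S'$. Split subsets are closed under complements and intersections. Let the $S_j$ be the minimal nonempty split subsets. They partition $S$ and the kernel decomposes accordingly, so $V=\bigoplus_jV_{S_j}$. Observe that $S'$ is split as soon as
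\begin{equation}\label{split}
M_{S'}\cap M_{B\smallsetminus S'}\subseteq M_{B^\circ}.
\end{equation}

Assume by contradiction that the diameters are unbounded. After translating, we have balls
\[B_i=\{q\in\R^n:\ |q|^2+2\langle q,x_i\rangle\le 0\}\]
such that the diameter of the cluster of $0\in\partial B_i$ tends to infinity. In particular $|x_i|\to\infty$. Extracting, we can suppose that $\langle q,x_i\rangle$ has a limit in $[-\infty,+\infty]$ for each $q\in Q$. Let $L$ be the set of $q$ for which the limit is finite, and $Q^-$ the set of $q$ for which it is $-\infty$. Then $L$ is a proper subgroup with torsion-free quotient, so $Q=L\oplus Q'$ with $Q'\neq\{0\}$. Write $x_i=y_i+w_i$, with $y_i$ in the real span of $L$ and $w_i$ orthogonal to $L$. The sequence $(y_i)$ converges; say $|y_i|\le c$. Set $\Phi=\{q\in L:|q|\le 2c\}$.

We claim that for large $i$,
\begin{equation}\label{face}
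B_i\cap L\subseteq\Phi,\qquad\text{and}\qquad\langle q,w_i\rangle<0\ \text{ for all }q\in(B_i\cap Q)\smallsetminus L.
\end{equation}
Indeed, let $q\in B_i\cap Q$ satisfy $\langle q,w_i\rangle\ge 0$. Then $|q|^2+2\langle q,w_i\rangle\le 2c|q|$, whence $|q|\le 2c$ and $\langle q,w_i\rangle\le 2c^2$. But $|\langle q,w_i\rangle|$ tends to infinity for each of the finitely many $q\in Q\smallsetminus L$ of norm $\le 2c$. This proves the claim.

Let $\prec_i$ be the order on $Q'$ given by comparing values of $\langle\cdot,w_i\rangle$, ties being broken by a fixed order. These orders converge to an order $\prec$, whose set of negative elements is $Q^-\cap Q'$. Thus $K(\prec)=M_L\cap M_{Q^-}$. By (\ref{acc}), there is a finite subset $F\subseteq Q^-$ with $M_\Phi\cap K(\prec)\subseteq M_F$. For large $i$, we have $F\subseteq B_i^\circ$ by definition of $Q^-$, and $K(\prec_i)=K(\prec)$ by Lemma \ref{orders}. Hence
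\begin{equation}\label{lead}
M_\Phi\cap K(\prec_i)\subseteq M_{B_i^\circ}.
\end{equation}

For large $i$, we now check (\ref{split}) for $S'=\partial B_i\cap L$. Let $a\in M_{S'}\cap M_{B_i\smallsetminus S'}$. Write $a=b+b'$ with $b\in M_{B_i^\circ\cap L}$ and $b'\in M_{B_i\smallsetminus L}$. By the first half of (\ref{face}), $b'=a-b$ belongs to $M_\Phi$. By the second half, it then belongs to $K(\prec_i)$. So $b'\in M_{B_i^\circ}$ by (\ref{lead}), and $a\in M_{B_i^\circ}$. Thus $S'$ is split. The cluster of $0$ is therefore contained in the fixed finite set $\Phi$, a contradiction.
\end{proof}

\section{Metabelian groups}

\subsection{Reduction to a free abelian quotient}\label{s-red}

We return to the setting of the introduction. Let $Q_1\simeq\Z^n$ be a cocompact lattice in $Q$, and $G_1$ its preimage in $G$. Then $G_1$ is closed and cocompact, so it is compactly generated and its inclusion in $G$ is a quasi-isometry \cite[Prop.\ 4.C.11]{CH}. Restriction identifies $Q^*$ with $Q_1^*$.

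Given $\chi\in Q^*$, choose a compact subset $K$ with $Q=Q_1+K$. Translating $K$ by an element of $Q_1$, we can suppose that $\chi\le 0$ on $K$. Then $Q_\chi\subseteq(Q_1)_\chi+K$. This has two consequences. First, $(G_1)_\chi$ is at finite Hausdorff distance from $G_\chi$. Second, if a compact subset $\Omega$ generates $M$ over $Q_\chi$, then the compact subset $K\cdot\Omega$ generates it over $(Q_1)_\chi$; hence $\Gamma_{Q_1}(M)=\Gamma_Q(M)$.

So the three conditions of Theorem \ref{sigma} are unchanged when $G$ is replaced with $G_1$. If $n=0$, then $G_1$ is abelian and all three hold. {\it Until the end of \S\ref{s-nec}, we assume $Q=\Z^n$ with $n\ge 1$.} Let $\pi:G\to Q$ be the projection. We fix $\chi\in Q^*$, viewed as a linear form on $\R^n$ and rescaled to have norm $0$ or $1$, and we set
\[E=\{x\in\R^n:\chi(x)\ge 0\}.\]

\subsection{Components over balls}\label{s-comp}

Lift the standard basis of $Q$ to $s_1,\dots,s_n\in G$. Choose a compact symmetric neighborhood $\Omega$ of $0$ in $M$, containing all commutators $s_ks_ls_k^{-1}s_l^{-1}$, and large enough that $\Omega\cup\{s_1^{\pm1},\dots,s_n^{\pm1}\}$ generates $G$. We use the corresponding word metric and Cayley graph, with edges given by right multiplication. Note that $\pi$ is $1$-Lipschitz. Let $M_0$ be the subgroup generated by $\Omega$, and define $M_X$ as in \S\ref{s-mod}.

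A {\bf lattice ball} is a nonempty intersection of $Q$ with a Euclidean ball; open and closed balls give the same notion. For $P\subseteq Q$, a {\bf component over $P$} is the vertex set of a connected component of the subgraph induced on $\pi^{-1}(P)$. The group $M$ permutes the components over $P$ by left multiplication.

\begin{lem}\label{comp}
Let $P$ be a lattice ball or a half-space $H(u,h)$. Then every component over $P$ projects onto $P$, and $M$ acts transitively on these components, with stabilizer $M_P$.
\end{lem}
\begin{proof}
A half-space is an ascending union of lattice balls, so we can assume that $P$ is a lattice ball. Let $o$ be a lattice point closest to the center of a ball defining $P$. For each $q\in P$, all lattice points of the axis-parallel box with opposite corners $o$ and $q$ belong to $P$. The union of these boxes is a cube complex, which is star-shaped about $o$. Its $1$-skeleton is the graph induced on $P$ by the standard grid, because of any two adjacent points, one lies in the box of the other. Hence this graph is connected, and it becomes simply connected when its unit squares are filled in.

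Lifting paths, we see that every component $C$ projects onto $P$, and transitivity follows. For $g\in C$ and $\omega\in\Omega$, we have $(t^{\pi(g)}\omega)g=g\omega\in C$. So $M_P$ stabilizes $C$, and the edges labeled by $\Omega$ become loops in $M_P\backslash\pi^{-1}(P)$. The other edges make this quotient a covering of the graph $P$. Unit squares lift to closed paths, since $\Omega$ contains the commutators. So the covering is trivial. If $a\in M$ stabilizes $C$, a path in $C$ from $g$ to $ag$ projects to a closed path in $P$, hence is closed in the covering. This means that $a\in M_P$.
\end{proof}

Any two elements of $G$ are joined by a path, which lies over some lattice ball. So the lemma shows that $M_0$ generates $M$ as a module, and the results of \S\ref{s-mod} apply. For the same reason, the poset
\[\cZ=\{C\subseteq G:\ C\text{ is a component over some lattice ball}\},\]
ordered by inclusion, is directed. In particular $\cZ$ is contractible.

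\subsection{The radius filtration}

For a finite nonempty subset $F\subseteq Q$, consider $f_F(x)=\max_{q\in F}|q-x|^2$. Let $\rho(F)^2$, with $\rho(F)\ge 0$, be its minimum on $E$, attained at $x_F$. Since $E$ and $x\mapsto f_F(x)-|x|^2$ are convex, we have $f_F(x)\ge\rho(F)^2+|x-x_F|^2$ for all $x\in E$. In particular $x_F$ is unique. Let $B_F$ be the closed ball with center $x_F$ and radius $\rho(F)$. For nonempty $F'\subseteq B_F\cap Q$, we obtain
\begin{equation}\label{strong}
|x_F-x_{F'}|^2\le\rho(F)^2-\rho(F')^2.
\end{equation}
So either $\rho(F')<\rho(F)$, or $B_{F'}=B_F$. Balls of the form $B_F$ are called {\bf critical}. A critical ball $B$ equals $B_{B\cap Q}$, and hence is determined by its lattice points.

For $0<r\le\infty$, let $\cP_r$ be the poset of lattice balls $P$ with $\rho(P)<r$, and define
\[\cZ_r=\{C\in\cZ:\ \pi(C)\in\cP_r\}.\]

\begin{lem}\label{balls}
If $\rho(F)<r<\infty$, then $\cP_r(F)$ is contractible.
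\end{lem}
\begin{proof}
Apply Lemma \ref{convex} to $X=E$ and the subsets $U_q=\{x\in E:|q-x|<r\}$, for $q\in Q$.
\end{proof}

\begin{prop}\label{model}
We have $\chi\in\Sigma^m(G)$ (resp.\ $\chi\in\Sigma^m(G;R)$) if and only if $(\cZ_i)_{i\ge 1}$ is essentially $(m-1)$-connected (resp.\ acyclic).
\end{prop}
\begin{proof}
Set $\cR_i=\Rips_i(\{g\in G:\chi(g)\ge -i\})$. We can use $(\cR_i)$ in place of $(\Rips_i(G_\chi))$. This is trivial if $\chi=0$. Otherwise, pick $g_i$ with $\chi(g_i)\ge i$. For large $j$, the map $\sigma\mapsto\sigma g_i$ sends $\cR_i$ into $\Rips_j(G_\chi)$. It is homotopic in $\cR_j$ to the inclusion, through $\sigma\mapsto\sigma\cup\sigma g_i$, and on $\Rips_i(G_\chi)$ this homotopy stays in $\Rips_j(G_\chi)$.

We compare $(\cR_i)$ with $(\cZ_i)$ by Lemma \ref{fibre}, where $\sigma\lhd C$ means $\sigma\subseteq C$.

Let $C\in\cZ_i$ and $P=\pi(C)$. Then $\chi\ge -i$ on $C$, so $\cR_j(C)=\Rips_j(C)$ for $j\ge i$. By Lemma \ref{comp}, $C$ is a finite union of cosets $M_Pg$. It is thus at finite Hausdorff distance from $M_P$, which is an open, compactly generated abelian subgroup of $G$. So $\Rips_i(C)\subseteq\Rips_j(C)$ is $m$-trivial for some $j$. Since $P$ has diameter $<2i$, Lemma \ref{comp} leaves finitely many possibilities for $C$ up to left translation. Hence $j$ can be chosen independently of $C$.

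Let $\sigma\in\cR_i$ and $g\in\sigma$. Let $C^*$ be the component containing $g$ over the lattice ball $\{q:|q-\pi(g)|<2i\}$. It contains $\sigma$, and it contains every member of $\cZ_i(\sigma)$. As $\pi(g)$ is at distance $\le i$ from $E$, we have $C^*\in\cZ_{3i}$. So the inclusion $\cZ_i(\sigma)\subseteq\cZ_{3i}(\sigma)$ factors through a cone, and is $m$-trivial.
\end{proof}

\subsection{Descending links}

For $m\ge 0$, consider the following condition, which is vacuous for $m=0$:
\begin{equation}\tag{$\mathrm{T}_m$}
\forall\, u_1,\dots,u_m\in\Delta,\quad\exists\, y\in E:\quad\langle y,u_i\rangle>0\ \text{ for all }i.
\end{equation}

\begin{lem}\label{sep}
For $m\ge 1$, Condition $(\mathrm{T}_m)$ holds if and only if neither $0$ nor $\chi$ belongs to $\Gamma^{[m]}$.
\end{lem}
\begin{proof}
The second condition says that for all $u_1,\dots,u_m\in\Delta$, the convex hull of the forms $\psi_i=-\langle u_i,\cdot\rangle$ misses the closed cone $\R_{\ge 0}\chi$. By the separation theorem, this amounts to the existence of $y$ with $\psi_i(y)<0\le\chi(y)$ for all $i$.
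\end{proof}

If $B$ is a critical ball of radius $r$ and $C$ is a component over $B\cap Q$, the {\bf descending link} of $C$ is $\Lk(C)=\{C'\in\cZ_r:C'\subseteq C\}$.

\begin{prop}\label{link}
Assume $(\mathrm{T}_m)$, where $m\ge 0$. There is $r_0>0$ such that $\Lk(C)$ is $(m-1)$-connected whenever $r\ge r_0$.
\end{prop}
\begin{proof}
Let $x$ be the center of $B$. We use the notation $S$, $V$, $S_j$, $D$ of Theorem \ref{clusters}, and set $P^\circ=B^\circ\cap Q$. We take $r_0>\sqrt n$, so that $P^\circ$ is a lattice ball. Consider the convex cone $E_x=\R_{\ge 0}(E-x)$, which contains $E$. For $y\in E_x$, put
\[T(y)=\{z\in S:\ \langle y,z-x\rangle>1\}.\]
We begin with two observations.

(a) {\it A nonempty subset $F\subseteq B\cap Q$ satisfies $\rho(F)<r$ if and only if $F\cap S\subseteq T(y)$ for some $y\in E_x$.} Indeed, given $y$, for small $\eps>0$ the point $x+\eps y$ lies in $E$ and is at distance $<r$ from all points of $F$. Conversely, if $\rho(F)<r$, then each $z\in F\cap S$ satisfies $|z-x_F|<|z-x|$, hence $\langle x_F-x,z-x\rangle>0$. So we can take for $y$ a large multiple of $x_F-x$.

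(b) {\it For every affine function $\ell$, the set $P^\circ\cup\{z\in S:\ell(z)<0\}$ is a lattice ball.} Indeed, for small $\eps>0$ it is the set of $q\in Q$ such that $|q-x|^2-r^2+\eps\ell(q)<0$.

Let $\cT=\{T\subseteq S:P^\circ\cup T\in\cP_r\}$. By (a) and (b), every $T(y)$ belongs to $\cT$, and every member of $\cT$ is contained in some $T(y)$. Lemma \ref{convex}, with $X=E_x$, yields:
\begin{equation}\label{contr}
\cT(F)\text{ is contractible whenever }F\subseteq T(y)\text{ for some }y\in E_x.
\end{equation}

Let $C'\in\Lk(C)$ and $P'=\pi(C')$. On $\partial B$, the inequality defining an open ball is equivalent to an affine one. So $P^\circ\cup P'$ is a lattice ball by (b), and it belongs to $\cP_r$ by (a). Send $C'$ to the component over $P^\circ\cup P'$ containing it. This self-map of $\Lk(C)$ is order-preserving, idempotent, and $\ge$ the identity. Hence $\Lk(C)$ is homotopy equivalent to its image, which consists of the components over the sets $P^\circ\cup T$, $T\in\cT$, that are contained in $C$.

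Fix a component $C^\circ\subseteq C$ over $P^\circ$. To $T\in\cT$ and $a\in M_B$, associate the component over $P^\circ\cup T$ containing $aC^\circ$. By Lemma \ref{comp}, and since $M_B/M_{P^\circ\cup T}=V/V_T$, this identifies the above image with the poset $\cL$ of Lemma \ref{cosets}.

By Theorem \ref{clusters}, Lemma \ref{cosets} and (\ref{contr}), it remains to see that, for large $r$, any union of at most $m$ clusters with $V_{S_j}\neq\{0\}$ is contained in some $T(y)$. The empty union is contained in $T(0)$. This settles the case $m=0$, and also the case $\Delta=\emptyset$, in which $V=\{0\}$ for large $r$ by Lemma \ref{inward}. In the other cases, the function
\[(u_1,\dots,u_m)\mapsto\max_{y\in E,\;|y|\le 1}\ \min_i\,\langle y,u_i\rangle\]
is continuous and positive on the compact set $\Delta^m$, hence is $\ge 3\eta$ for some $\eta>0$. Take $r_0\ge D/\eta$ large enough for Lemma \ref{inward} to apply. Then for each cluster with $V_{S_j}\neq\{0\}$, there is $u_j\in\Delta$ such that $|(z-x)/r-u_j|\le 2\eta$ for all $z\in S_j$. Given at most $m$ such clusters, we therefore find $y\in E$ with $\langle y,z-x\rangle\ge\eta r>0$ on their union. A large multiple of $y$ is as required.
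\end{proof}

\subsection{Connectivity of the filtration}

When $\chi$ is irrational, the set of critical radii need not be discrete. We therefore order the critical balls by a rank.

\begin{prop}\label{morse}
Assume $(\mathrm{T}_m)$, where $m\ge 0$, and let $r_0$ be as above. Then the pair $(\cZ_{r'},\cZ_r)$ is $m$-connected whenever $r_0\le r<r'\le\infty$.
\end{prop}
\begin{proof}
Say that $B'$ precedes the critical ball $B$ if $B'=B_F\neq B$ for some nonempty $F\subseteq B\cap Q$. Each critical ball has finitely many predecessors, all of smaller radius.

There is no infinite sequence $B_0,B_1,\dots$ in which each $B_{k+1}$ precedes $B_k$. Indeed, the radii would converge, so by (\ref{strong}) the distance between consecutive centers would tend to $0$. For every $N$, some $N$ consecutive balls would then lie in a single ball of radius $1+\mathrm{radius}(B_0)$. Such a ball has a bounded number of lattice points, while the sets $B_k\cap Q$ are pairwise distinct. This is absurd for large $N$. By K\"onig's lemma, the finite sequences of this kind starting at $B$ have a maximal number of steps, which we call the rank of $B$. Predecessors have smaller rank.

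Define the rank of $C\in\cZ$ as that of $B_{\pi(C)}$. Let $W_k$ be the union of $\cZ_r$ and the set of elements of $\cZ_{r'}$ of rank $<k$. These subposets are downward closed, $W_0=\cZ_r$, and $\bigcup_kW_k=\cZ_{r'}$. It suffices to show that each pair $(W_{k+1},W_k)$ is $m$-connected.

Consider the cones $\cZ_{\le C}$, where $C$ is a component over $B\cap Q$, and $B$ is a critical ball of rank $k$ with radius in $[r,r')$. They are contained in $W_{k+1}$. For $C'\in\cZ_{\le C}$, there are two possibilities. Either $B_{\pi(C')}$ precedes $B$; then $C'\in\Lk(C)$ and $C'\in W_k$. Or $B_{\pi(C')}=B$; then $C'\notin\Lk(C)$ and $C'\notin W_k$, and $C'$ determines $B$ and $C$. Every element of $W_{k+1}\smallsetminus W_k$ occurs in this second way.

Thus the complex $W_{k+1}$ is obtained from $W_k$ by gluing each cone $\cZ_{\le C}$ along $\Lk(C)$, and distinct cones meet only inside $W_k$. By Proposition \ref{link}, each pair $(\cZ_{\le C},\Lk(C))$ is $m$-connected. So, up to homotopy, only cells of dimension $>m$ are attached.
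\end{proof}

\subsection{Essential spheres}\label{s-nec}

\begin{prop}\label{sphere}
Let $m\ge 1$. Assume that $(\mathrm{T}_{m-1})$ holds and $(\mathrm{T}_m)$ fails. Then $\tilde H_{m-1}(\cZ_r;R)\neq\{0\}$ for all large enough $r<\infty$.
\end{prop}
\begin{proof}
Let $u_1,\dots,u_m\in\Delta$ violate $(\mathrm{T}_m)$. They are pairwise distinct, by $(\mathrm{T}_{m-1})$. Set $H_i=H(u_i,r)$. Every $P\in\cP_r$ is contained in some $H_i$: indeed $P$ lies in an open ball of radius $r$ with center $x\in E$, and $\langle x,u_i\rangle\le 0$ for some $i$.

Choose $q_i\in Q\smallsetminus H_i$ with $|q_i-ru_i|\le 2\sqrt n$. Since $H_i-q_i\subseteq H(u_i,0)$, Lemma \ref{delta} provides an element $a_i\in M_{q_i}\smallsetminus M_{H_i}$. For nonempty $I\subseteq\{1,\dots,m\}$, put $F_I=\{0\}\cup\{q_j:j\notin I\}$. For large $r$ we have
\begin{equation}\label{large}
q_j\in H_i\ \text{ for all }j\neq i,\qquad\text{and}\qquad\rho(F_I)<r\ \text{ for all }I.
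\end{equation}
The first assertion holds because $\langle u_i,u_j\rangle<1$. For the second, $(\mathrm{T}_{m-1})$ gives $y\in E$ with $\langle y,u_j\rangle>0$ for all $j\notin I$. After shrinking $y$, we have $|y|<1$ and $|u_j-y|<1$ for these $j$. For large $r$, the open ball of center $ry$ and radius $r$ then contains $F_I$. We now fix $r$ satisfying (\ref{large}).

Let $\cJ$ be the poset of families $(D_i)_{i\in I}$, where $I\subseteq\{1,\dots,m\}$ is nonempty and $D_i$ is a component over $H_i$, ordered by restriction. It is the face poset of a join of $m$ discrete sets, and has dimension $m-1$. For $C\in\cZ_r$, let $\theta(C)\in\cJ$ be the family, indexed by $\{i:\pi(C)\subseteq H_i\}$, of the components containing $C$. The map $\theta:\cZ_r\to\cJ$ reverses the order, so it is simplicial.

Let $D_i^0$ be the component over $H_i$ containing the identity. By Lemma \ref{comp}, $a_iD_i^0\neq D_i^0$. Hence the families
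\[\tau=\big((\eps_ia_i)D_i^0\big)_{i\in I},\qquad\eps_i\in\{0,1\},\]
form a subposet $\cO\subseteq\cJ$ which is a subdivided join of $m$ pairs of points, that is, an $(m-1)$-sphere. As $\cJ$ has no $m$-simplex, the fundamental class of $\cO$ is nonzero in $\tilde H_{m-1}(\cJ;R)$. It is thus enough to factor the inclusion $\cO\subseteq\cJ$ through $\theta$, up to homotopy.

For $\tau$ as above, set $a_\tau=\sum_{i\in I}\eps_ia_i\in M\subseteq G$, and
\[\cZ^\tau=\{C\in\cZ_r:\ F_I\subseteq\pi(C),\ a_\tau\in C\}.\]
As $\pi(a_\tau)=0\in F_I$, the projection is an isomorphism $\cZ^\tau\to\cP_r(F_I)$. So $\cZ^\tau$ is contractible, by (\ref{large}) and Lemma \ref{balls}. If $\tau\le\tau'$, then $a_{\tau'}-a_\tau$ belongs to $M_{F_I}$, which stabilizes every $C\in\cZ^\tau$; hence $\cZ^\tau\subseteq\cZ^{\tau'}$. The carrier principle gives a map $\varphi:\cO\to\cZ_r$ sending each simplex with top element $\tau$ into $\cZ^\tau$.

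Let $C\in\cZ^\tau$ and suppose $\pi(C)\subseteq H_i$. Then $i\in I$, because $q_i\notin H_i$. By (\ref{large}), $a_\tau\equiv\eps_ia_i$ modulo $M_{H_i}$, so $C\subseteq(\eps_ia_i)D_i^0$. This proves that $\theta(\cZ^\tau)\subseteq\cJ_{\le\tau}$. So $\theta\circ\varphi$ and the inclusion of $\cO$ are both carried by the cones $\cJ_{\le\tau}$, and they are homotopic.
\end{proof}

\subsection{Characterization of the compactness properties}\label{s-end}

\begin{proof}[Proof of Theorems \ref{sigma} and \ref{main}]
We prove the equivalences of Theorem \ref{sigma}. By \S\ref{s-red} we can assume $Q=\Z^n$ with $n\ge 1$, and by Lemma \ref{sep} we can replace (\ref{i-tame}) with $(\mathrm{T}_m)$. The implication (\ref{i-htp})$\Rightarrow$(\ref{i-hml}) was noted in \S\ref{s-sigma}.

Suppose that $(\mathrm{T}_m)$ holds. Since $\cZ_\infty=\cZ$ is contractible, Proposition \ref{morse} shows that $\cZ_r$ is $(m-1)$-connected for all $r\ge r_0$. By Proposition \ref{model}, $\chi\in\Sigma^m(G)$.

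Suppose that $(\mathrm{T}_m)$ fails, and let $k\in\{1,\dots,m\}$ be minimal such that $(\mathrm{T}_k)$ fails. Proposition \ref{morse}, applied with $k-1$, gives $r_0$ such that
\[\tilde H_{k-1}(\cZ_{r_0};R)\to\tilde H_{k-1}(\cZ_r;R)\]
is surjective for all $r>r_0$. By Proposition \ref{sphere}, its target is nonzero for all large $r$. So $(\cZ_i)$ is not essentially $(m-1)$-acyclic, and $\chi\notin\Sigma^m(G;R)$ by Proposition \ref{model}.

Theorem \ref{main} is the case $\chi=0$. The final formula of Theorem \ref{sigma} follows by taking $M=\overline{[G,G]}$, for which $Q^*=G^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
(\ref{c1}) By Theorem \ref{sigma} with $m=1$, a nonzero $\chi\in G^*$ lies outside $\Gamma(G)$ if and only if $G_\chi$ is coarsely connected, and likewise for a quotient $G/N$. For $\chi\in(G/N)^*$, the space $(G/N)_\chi$ is a Lipschitz image of $G_\chi$. Hence $\Gamma(G/N)\subseteq\Gamma(G)$, and tameness passes to the quotient.

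(\ref{c2}) We saw in \S\ref{s-comp} that $M$ is compactly generated as a module over a lattice in $Q$. So $M\rtimes Q$ is compactly generated, and Theorem \ref{main} applies to both groups with the same cone $\Gamma_Q(M)$.

(\ref{c3}) By Carath\'eodory's theorem, an $(n+1)$-tame cone in an $n$-dimensional space is $m$-tame for every $m$.
\end{proof}

\section{Two counterexamples}

\begin{ex}[Theorem \ref{clusters} fails for cubes]
Let $(i,j)\in\Z^2$ act on the discrete module $M=\Z[X^{\pm1}]$ as multiplication by $X^i$, and let $M_0=\Z$. For the square $B=[-k,k]^2$, with $k$ a positive integer, all lattice points $z$ of the right-hand side give the same nonzero subgroup $V_z=\Z X^k$ of $M_B/M_{B^\circ}$. They must therefore lie in a single cluster, whose diameter is at least $2k$.

The same module shows that clusters cannot be taken to be singletons, even for large round balls: consider the ball centered at $(0,1/2)$ whose boundary passes through $(k,0)$ and $(k,1)$.
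\end{ex}

\begin{ex}[Corollary \ref{coro}(\ref{c1}) fails in derived length 3]
Abels \cite{A79} constructed a finitely presented $3$-step solvable group with center isomorphic to $\Z[1/p]$. This center is not finitely generated as a normal subgroup, so the corresponding quotient is not of type $\mathrm{F}_2$.
\end{ex}

\end{document}
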